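\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

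\begin{document}

\title{Quantum Oscillons, Exponential Decay, and Fermi's Golden Rule in the $P(\phi)_2$ Quantum Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantized nonlinear Klein--Gordon equation in two space-time dimensions, the $P(\phi)_2$ model, without cutoffs and at small coupling $\lambda$. If the quartic term is attractive, any number $n$ of particles bind in the non-relativistic approximation. These states are the quantum oscillons. The relativistic theory does not conserve particle number, and all but the lightest of them are expected to decay.

We prove that for every $n$ the survival amplitude of the $n$-particle oscillon is exponential, up to an error that vanishes with $\lambda$, for all times up to any fixed power of $1/\lambda$. We also compute the decay rate. For generic $P$ its leading term is an explicit positive multiple of $\binom{n+2}{5}\lambda^4$. For generic even $P$, including $\phi^6-\phi^4$, it is an explicit positive multiple of $\binom{n+3}{7}\lambda^5$. The proof uses a normal form for the transfer matrix, complex scaling at the $n$-particle threshold, and weighted estimates near multiple collisions.
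\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
When its nonlinearity is attractive at small amplitude, the equation
\begin{equation}\label{NLKG}
\partial_t^2\phi-\partial_x^2\phi+\phi+\lambda P'(\phi)=0,\qquad (t,x)\in\bR^2,
\end{equation}
has localized oscillations with a very long life, called oscillons. Dashen, Hasslacher and Neveu \cite{DHN} quantized such oscillations semiclassically and interpreted the levels as bound states of $n=2,3,\dots$ elementary particles. In the sine-Gordon model integrability makes all these states stable. In a non-integrable model one expects a state to decay as soon as it is heavier than two particles and no symmetry protects it. Mussardo \cite{Mu} argued semiclassically, in theories with kinks, that generically only the two lightest particles over a vacuum are stable. Hertzberg \cite{He} proposed that quantum oscillons decay because three or four slow constituents turn into two fast ones. This would give a power law for the rate, whereas classical radiation is smaller than every power of the amplitude \cite{SK}.

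For small $\lambda$ the quantum field theory of \eqref{NLKG} was constructed by Glimm, Jaffe and Spencer \cite{GJS1,GJS2}. It satisfies the Wightman axioms. It is therefore a well-posed problem to decide whether this theory has the predicted states, whether they decay exponentially, and at what rate.

Three features make the problem difficult. By Haag's theorem, the Hamiltonian is not a perturbation of the free Hamiltonian on Fock space. There is no unperturbed eigenvalue to follow, because the state emerges from the $n$-particle threshold, inside the continua of fewer particles. Finally, the lifetime is a high power of $1/\lambda$, while the perturbation series is only asymptotic.

We make the following assumption throughout.

\begin{assu}\label{assu}
$P(\phi)=\sum_{k\ge3}a_k\phi^k$ is a real polynomial which is bounded below, and $a_4<0$.
\end{assu}

The bare mass is $1$ and the interaction is Wick ordered with respect to it. With lengths in units of $1/\lambda$ and energies in units of $\lambda^2$, the formal non-relativistic limit of the $n$-particle sector is the attractive Bose gas
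\begin{equation}\label{LL}
h_n=-\frac12\sum_{i}\partial_i^2-g\sum_{i<l}\delta(x_i-x_l),\qquad g=3|a_4|.
\end{equation}
At zero total momentum its ground state is McGuire's function \cite{McG}
\begin{equation}\label{McGuire}
\psi_n(x)=c_n\exp\Big(-\frac g2\sum_{i<l}|x_i-x_l|\Big),\qquad E_n=-\frac{g^2}{24}n(n^2-1),
\end{equation}
which we normalize by $\int|\psi_n(0,x_2,\dots,x_n)|^2dx_2\cdots dx_n=1$.

\subsection{Related Works}
The low part of the mass spectrum of $P(\phi)_2$ is well understood. The isolated one-particle shell was found in \cite{GJS1}. Spencer's estimates on the Bethe--Salpeter kernel \cite{Sp} led to an analysis of the two-particle region by Spencer and Zirilli \cite{SZ}, Dimock and Eckmann \cite{DE1,DE2}, and Glimm and Jaffe \cite{GJ79}. It includes the two-particle bound state, and \cite{DE2} also treats resonances in that region. Dimock \cite{D77} derived the two-body non-relativistic limit. Neves da Silva \cite{NdS} studied three-particle bound states in even models, and Combescure and Dunlop \cite{CD} studied three-body asymptotic completeness. The bound states in these works are stable. We know of no published rigorous result on the embedded $n$-particle states or on their lifetimes.

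In relativistic field theory the exponential law is usually obtained by resumming part of the perturbation series; see \cite{MT,FP}. Rigorous decay laws are available in quantum mechanics \cite{Hu} and in non-relativistic QED \cite{AFFS}, where the starting point is an eigenvalue of an unperturbed Hamiltonian.

Several of our tools are classical. Polynomials in the field were used to describe low energy states in \cite{GJS1,GJS2} and in Frochaux's variational method \cite{Fr}. Cluster operators go back to Minlos and Sinai \cite{MS}. We use complex scaling \cite{BC71}, the Combes--Thomas argument \cite{CT}, and Hunziker's way of passing from a pole to a decay law \cite{Hu}. Removing non-resonant terms before applying the golden rule is standard in the theory of radiation damping \cite{SW,BC11}. The decay mechanism that we confirm is the one proposed in \cite{He}.

\subsection{Main Result}
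Let $\cH$, $H$ and $\Omega$ be the Hilbert space, the Hamiltonian and the vacuum of the theory, and put $\omega=(1-\partial_x^2)^{1/2}$. To a symmetric function $F\in L^2(\bR^q)$ we associate the vector
\begin{equation}\label{Jintro}
JF=\frac1{\sqrt{q!}}\int\big((\sqrt{2\omega})^{\otimes q}F\big)(x)\,[\phi(0,x_1)\cdots\phi(0,x_q)]\,\Omega\;dx .
\end{equation}
The bracket denotes Wick ordering in the interacting vacuum. It is generated by $[e^{\phi(f)}]=e^{\phi(f)}/\langle e^{\phi(f)}\rangle$. At $\lambda=0$, $JF$ is the Fock vector with wave function $F$. We will see that $\|JF\|=(1+O(\lambda))\|F\|$.

Fix a Schwartz function $f$ on $\bR$ with $\|f\|_2=1$. The $n$-particle oscillon at rest, with momentum spread $\eta$, is the state
\begin{equation}\label{state}
\Psi=\frac{J\mathbf F}{\|J\mathbf F\|},\qquad
\mathbf F(x)=\eta^{1/2}f\Big(\eta\,\frac{x_1+\dots+x_n}{n}\Big)\,\lambda^{(n-1)/2}\psi_n(\lambda x).
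\end{equation}
Define
\begin{equation}\label{gamma}
\begin{aligned}
j&=3,&\gamma_n&=60\sqrt5\;a_4^2\,a_5^2\binom{n+2}{5}&&\text{if $P$ is not even},\\
j&=4,&\gamma_n&=\frac{18225\sqrt3}{16}\,|a_4|^3a_6^2\binom{n+3}{7}&&\text{if $P$ is even}.
\end{aligned}
\end{equation}

\begin{thm}\label{main}
Let Assumption \ref{assu} hold, and fix integers $n\ge2$ and $\ell\ge6$. There are $M(\lambda)\in\bR$ and $\Gamma(\lambda)\ge0$ such that
\begin{equation}\label{law}
\sup_{0\le t\le\lambda^{-\ell}}\Big|\langle\Psi,e^{-\ri tH}\Psi\rangle-e^{-\ri tM-\Gamma t/2}\Big|\longrightarrow0\qquad\text{as }\lambda\downarrow0,
\end{equation}
uniformly in $0<\eta\le\lambda^{3\ell+1}$. Moreover,
\begin{align}
M&=n(1+m_2\lambda^2)-\tfrac38a_4^2\,n(n^2-1)\lambda^2+o(\lambda^2),\label{mass}\\
\Gamma&=(\gamma_n+o(1))\,\lambda^{j+1},\label{width}
\end{align}
where the real constant $m_2$ depends only on $P$.
\end{thm}

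\begin{cor}\label{BW}
Suppose in addition that $n\ge j$ and $a_{j+2}\neq0$, so that $\gamma_n>0$. Let $\mathsf M$ be the mass operator. The distribution of $(\mathsf M-M)/\Gamma$ in the state $\Psi$ converges weakly to the Breit--Wigner law $\frac1{2\pi}(s^2+\frac14)^{-1}ds$. In particular, the largest weight that $\Psi$ gives to any one mass shell tends to zero.
\end{cor}

\begin{rem}
If $a_5\neq0$, every oscillon with $n\ge3$ decays. If $P$ is even and $a_6\ne0$, every oscillon with $n\ge4$ decays. These are exactly the values of $n$ for which energy and parity allow a decay. For $n=2$, the binding energy $\frac94a_4^2\lambda^2$ in \eqref{mass} agrees with \cite{DE1}. The constant $m_2$ is the second order shift of the one-particle energy.
\end{rem}

\begin{rem}
Since $\ell$ is arbitrary, \eqref{law} covers a number of lifetimes larger than any prescribed power of $1/\lambda$. We make no claim about still later times, and we do not prove that the exact resolvent has a meromorphic continuation. If $a_{j+2}=0$, the theorem gives only the bound $\Gamma=o(\lambda^{j+1})$.
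\end{rem}

\subsection{Outline of Proof}
We work with $T=e^{-H}$, whose matrix elements are Euclidean correlation functions. We compress $T$ to the span $\cH_N$ of the vectors \eqref{Jintro} with $q\le N$. In suitable orthonormal coordinates the compression equals
$$
L=T_0+\lambda L_1+\dots+\lambda^{K-1}L_{K-1}
$$
up to $O(\lambda^K)$ in operator norm, where $T_0$ is the free transfer matrix. The coefficients $L_i$ are built from Feynman graphs and are therefore analytic under dilations. The exact theory need not have this property.

After a complex dilation, the sectors with fewer than $n$ particles have no spectrum near $e^{-n}$. On the energy scale $\lambda^2$ the $n$-particle sector converges to \eqref{LL} in the norm resolvent sense. This gives a simple eigenvalue $e^{-M+\ri\Gamma/2}$.

Norm convergence is far too weak to determine $\Gamma$. A vertex that absorbs $q$ particles sees the eigenvector only near a plane of codimension $q-1$. We prove convergence in a weighted norm that controls such traces, and find that this vertex contributes a source of size $\lambda\cdot\lambda^{(q-1)/2}$. The vertices $2\to1$ and $3\to1$ would give terms at least as large as the one we want. They are not resonant, and the normal form cancels them at zero momentum. The vertex $j\to2$ then dominates and yields \eqref{gamma}.

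It remains to show that the compression describes the true dynamics up to time $\lambda^{-\ell}$. Integration by parts in a Euclidean half-plane shows that $T$ raises the degree by only a bounded amount at each order in $\lambda$. States of high degree have high energy. Together these facts make the error $O(\lambda^K)$ once $N$ is large.

\subsection{Structure of the Paper}
Section \ref{Sec-prelim} states what we use from constructive field theory and derives two expansions from it. The operator $L$ is constructed in Section \ref{Sec-normal}, and its resonance is found in Section \ref{Sec-resonance}. Section \ref{Sec-asymptotic} computes the width. Section \ref{Sec-error} compares $L$ with the exact transfer matrix, and Section \ref{Sec-proof} completes the proof. The appendix concerns McGuire's function.

\subsection{Notations}
Positive constants $C,c$ may depend on $P$, $f$ and fixed integers such as $n,N,K$. They never depend on $\lambda$, on a volume cutoff, or on positions. The coupling $\lambda$ is small in terms of the same data, and $o(\cdot)$ refers to $\lambda\downarrow0$. Inner products are linear in the second argument. We write $\omega(k)=(1+k^2)^{1/2}$ and $\tau_0=e^{-n}$.

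\section{Preliminary}\label{Sec-prelim}

\subsection{The Euclidean Measure}
Let $\mu_0$ be the Gaussian measure on $\cS'(\bR^2)$ with covariance $\cC=(1-\Delta)^{-1}$. Points of the plane are written $y=(y^0,y^1)$. For a closed unit lattice square $\square$ put $V_\square=\int_\square\wick{P(\phi(y))}\,dy$. For a large square $\Lambda$, let $\mu_{\lambda,\Lambda}$ be the probability measure proportional to $\exp(-\lambda\sum_{\square\subset\Lambda}V_\square)\,\mu_0$. The only non-perturbative input of this paper is the following consequence of the cluster expansion \cite{GJS1,GJS2}; see also \cite{D74} and \cite[Chapter 18]{GJ}.

\begin{thm}[Glimm--Jaffe--Spencer]\label{GJS}
There are $\lambda_0,m_*>0$ such that the following hold for $0\le\lambda\le\lambda_0$.

(i) If $w$ is supported in a product of $l$ unit lattice squares, then
$$
\Big|\bE_{\lambda,\Lambda}\int w(y_1,\dots,y_l)\prod_{i=1}^l\wick{\phi(y_i)^{k_i}}\,dy\Big|\le C\|w\|_2,
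$$
where $C$ depends on $l$ and the $k_i$, but not on $\lambda$, $\Lambda$ or the squares.

(ii) As $\Lambda\uparrow\bR^2$, the moments converge to those of a Euclidean invariant, reflection positive measure $\mu_\lambda$. The corresponding Wightman theory has $H\ge m_*$ on $\Omega^\perp$.
\end{thm}

We recall the Osterwalder--Schrader construction. An $L^2(\mu_\lambda)$ limit $X$ of polynomials in the field at positive times defines a vector $\widehat X\in\cH$, with $\|\widehat X\|\le\|X\|_{L^2(\mu_\lambda)}$. These vectors are dense. Their inner product is $\langle\widehat Y,\widehat X\rangle=\bE_\lambda[\overline{\vartheta Y}X]$, where $\vartheta$ is time reflection. Translation by $t\ge0$ in time acts as $T^t$. By the gap and Euclidean invariance,
\begin{equation}\label{cluster}
|\bE_\lambda XY-\bE_\lambda X\,\bE_\lambda Y|\le e^{-m_*R}\|X\|_{L^2(\mu_\lambda)}\|Y\|_{L^2(\mu_\lambda)}
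\end{equation}
if $X$ and $Y$ depend on the field on opposite sides of a strip of width $R$.

\subsection{Localized Polynomials}
Let $\fk=H^{-1}(\bR^2)$, with the bilinear form $(f,f')=\int f\,\cC f'$. For a closed set $A$, let $e_A$ be the orthogonal projection of $\fk$ onto the distributions supported in $A$. We write $e_\pm$ and $e_0$ when $A$ is $\{\pm y^0\ge0\}$ or $\{y^0=0\}$.

A \emph{polynomial} of degree $q$ is a sum $X=\sum_{l\le q}\wick{\phi^{\otimes l}}(F_l)$ with symmetric kernels $F_l\in\fk^{\otimes l}$. It is \emph{supported} in $A$ if $e_A^{\otimes l}F_l=F_l$ for all $l$. Its norm in $L^2(\mu_0)$ is denoted by $\|X\|_0$. If $b$ is an operator on $\fk$, then $b_*X$ is the polynomial with kernels $b^{\otimes l}F_l$. The functional derivative $\nabla$ is normalized by $\nabla\phi(f)=f$. We use these standard facts about the free field \cite{Si}.
\begin{itemize}
\item[(F1)] $\|XY\|_0\le C\|X\|_0\|Y\|_0$ for polynomials of bounded degree, by hypercontractivity.
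\item[(F2)] $\|e_Ae_{A'}\|\le Ce^{-c\dist(A,A')}$, and $e_-e_+=e_0$ (the Markov property).
\item[(F3)] Restriction to the diagonal is bounded from $H^1(\bR^2)^{\otimes l}$ to $L^2(\bR^2)$, because $\cC(y)^l$ is integrable.
\item[(F4)] The map $\iota_tf=\delta_t\otimes\sqrt{2\omega}f$ is an isometry from $L^2(\bR)$ into $\fk$, with $\iota_0\iota_0^*=e_0$ and $\iota_0^*\iota_t=e^{-|t|\omega}$. The kernels of $\cC$ and $\omega^{\pm1/2}$ are smooth and decay exponentially off the diagonal. Hence $\iota_t$, $\iota_t^*$ and $e_0$ spread supports only by exponentially small tails.
\end{itemize}

\begin{defn}
Let $S\subset\bR^2$ be finite. We write $X=O_S(1)$ if $X=\sum_{R\ge1}X_R$, where $X_R$ is a polynomial supported within distance $R$ of $S$ and $\|X_R\|_0\le Ce^{-cR}$. The degrees and $|S|$ are understood to be bounded. All estimates are uniform in the positions of the points of $S$.
\end{defn}

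By (F1) this class is closed under products.

\begin{lem}\label{lem-local}
Let $X=O_S(1)$ have degree $q$, and let $K\ge1$.

(a) $X$ defines an element of $L^2(\mu_\lambda)$ of norm at most $C$.

(b) $\bE_\lambda X=\sum_{i<K}\lambda^ic_i(X)+O(\lambda^K)$, where $c_i(X)$ is the limit as $\Lambda\uparrow\bR^2$ of the $i$th Taylor coefficient of $\bE_{\lambda,\Lambda}X$.

(c) If $X$ is supported in $\{y^0\ge0\}$, there is a polynomial $X'=O_S(1)$ of degree at most $q+K\deg P$, supported in $\{y^0=0\}$, such that $\|\widehat X-\widehat{X'}\|\le C\lambda^K$.
\end{lem}

\begin{proof}
Gaussian integration by parts gives
\begin{equation}\label{moments}
\bE_{\lambda,\Lambda}\wick{\phi^{\otimes l}}(F)=\sum_\pi(-\lambda)^{|\pi|}\sum_{(\square_b)}\bE_{\lambda,\Lambda}\Big(F,\bigotimes_{b\in\pi}\nabla^{|b|}V_{\square_b}\Big),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,l\}$ and $\square_b\subset\Lambda$. Each term has the form in Theorem \ref{GJS}(i), with $w$ a diagonal restriction of $\cC^{\otimes l}F$. If $F$ is supported in a union $A$ of $v$ squares, (F2) and (F3) give $\|w\|_2\le C\|F\|\prod_be^{-c\dist(\square_b,A)}$. So $|\bE_{\lambda,\Lambda}Y|\le Cv^{\deg Y}\|Y\|_0$ for every polynomial $Y$ supported in $A$. We apply this to $|X_R|^2$, use (F1), and sum over $R$. This proves the bound in (a) uniformly in $\Lambda$. Polynomials in the fields $\phi(f)$ with $f\in C_c^\infty$ are dense. Therefore $X$ is defined under $\mu_\lambda$ by continuity, consistently with products, and its moments are the limits of those in finite volume.

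For (b) take $e=0$ and $Y=1$. For (c) take $e=e_-$, and let $Y$ be any polynomial with compact support in the lower half-plane. Define the $\fk$-valued polynomial
$$
Z=\int_0^1\big(e+s(1-e)\big)_*\,(1-e)\nabla X\,ds .
$$
Then $X-e_*X=\nabla^*Z$, where $\nabla^*$ is the Gaussian divergence. To check this, take $X=\wick{e^{\phi(f)}}$ and differentiate $\wick{e^{\phi(ef+s(1-e)f)}}$ in $s$. Since $(Z,\nabla Y)=0$, another integration by parts gives
\begin{equation}\label{IBP}
\bE_{\lambda,\Lambda}[YX]=\bE_{\lambda,\Lambda}[Y\,e_*X]+\lambda\,\bE_{\lambda,\Lambda}[Y\,\mathcal RX],\qquad
\mathcal RX=-\sum_{\square\subset\Lambda}(Z,\nabla V_\square).
\end{equation}
In case (c), $e_-$ acts on the kernels of $X$ as $e_0$, and squares in the lower half-plane do not contribute. Hence $e_*X$ is supported in $\{y^0=0\}$ and $\mathcal RX$ in $\{y^0\ge0\}$.

In both cases $e_*X$ and $Z$ are $O_S(1)$, by (F4). If $Z_R$ is supported in $A$, then $(Z_R,\nabla V_\square)$ is supported in $A\cup\square$ and has norm at most $Ce^{-c\dist(\square,A)}\|Z_R\|_0$. Thus $\mathcal RX=O_S(1)$, its degree is at most $q+\deg P$, and it converges as $\Lambda\uparrow\bR^2$. Iterating \eqref{IBP} $K$ times and bounding $\mathcal R^KX$ by (a) proves (b). In case (c) the limit of \eqref{IBP} says that $\widehat X=\widehat{e_*X}+\lambda\widehat{\mathcal RX}$, so we may take $X'=\sum_{i<K}\lambda^ie_*\mathcal R^iX$.
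\end{proof}

\subsection{Decay of Cumulants}
Let $\kappa_\lambda$ denote the joint cumulant under $\mu_\lambda$. Its Taylor coefficients are
$$
\kappa^{(i)}(X_1,\dots,X_l)=\frac{(-1)^i}{i!}\sum_{\square_1,\dots,\square_i}\kappa_0(X_1,\dots,X_l,V_{\square_1},\dots,V_{\square_i}).
$$

\begin{lem}\label{lem-cumulant}
Let each of the polynomials $X_1,\dots,X_l$ be supported in a unit square, and let $R$ be the diameter of the union of these squares. For every $K\ge0$,
$$
\Big|\Big(\kappa_\lambda-\sum_{i<K}\lambda^i\kappa^{(i)}\Big)(X_1,\dots,X_l)\Big|\le C\lambda^Ke^{-cR}\prod_a\|X_a\|_0 .
$$
For polynomials with values in Hilbert spaces, the same bound holds in the Hilbert tensor norm.
\end{lem}

\begin{proof}
Normalize $\|X_a\|_0=1$. If $R$ is large, a strip of width $cR$ separates the squares into two groups. The cumulant would vanish if all moments factorized across the strip. So \eqref{cluster} and Lemma \ref{lem-local}(a) give the case $K=0$. That case at $\lambda=0$ also gives $|\kappa^{(i)}|\le Ce^{-cR}$.

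The remainder of order $2K$ is therefore $O(e^{-cR})$. By Lemma \ref{lem-local}(b) it is also $O(\lambda^{2K})$. We take the geometric mean of these two bounds and add back the terms with $K\le i<2K$. For the last statement, apply the estimate to components in orthonormal bases and sum the squares.
\end{proof}

\section{Normal Form of the Transfer Matrix}\label{Sec-normal}

\subsection{Local Operators and Cluster Operators}
Let $\cF_N=\bigoplus_{q=1}^NL^2_{\rm sym}(\bR^q)$ and $T_0=\bigoplus_q(e^{-\omega})^{\otimes q}$. For a non-empty set $S\subset\bZ$ with $|S|\le N$, let $1_S$ be the projection onto the configurations with $\{\lfloor x_1\rfloor,\dots,\lfloor x_q\rfloor\}=S$. Let $d(S,S')$ be the Hausdorff distance. A ball of radius $R\ge1$ contains at most $CR^N$ such sets.

\begin{defn}
An operator $A$ on $\cF_N$ is \emph{local} if $\|1_SA1_{S'}\|\le Ce^{-cd(S,S')}$ for all $S,S'$.
\end{defn}

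\begin{lem}\label{lem-algebra}
Local operators form a $*$-algebra of bounded operators. If $A$ is local, then
$$\|A\|\le C\sup_{S,S'}\|1_SA1_{S'}\|^{1/2}.$$
If in addition $\|A^{-1}\|\le C$, then $A^{-1}$ is local.
\end{lem}

\begin{proof}
The first two statements follow from Schur's test and the polynomial growth of balls. By Schur's test again, conjugation by the weight $e^{\epsilon d(\cdot,S')}$ changes $A$ by $O(\epsilon)$. For small $\epsilon$ the conjugated operator therefore has a bounded inverse, uniformly in $S'$.
\end{proof}

Let $D_\theta F(x)=e^{q\theta/2}F(e^\theta x)$ on $L^2(\bR^q)$, and write $A(\theta)=D_\theta AD_{-\theta}$. The multiplier $\omega$ becomes $\omega_\theta(k)=(1+e^{-2\theta}k^2)^{1/2}$. Since $\re\sqrt z\ge\sqrt{\re z}$ when $\re z\ge0$, we have
\begin{equation}\label{omega}
\re\omega_\theta(k+\ri\sigma)\ge\big(1+\tfrac12k^2-2\sigma^2\big)^{1/2}\qquad\text{for }k\in\bR,\quad|\sigma|\le\tfrac14,\quad|\theta|\le\tfrac1{10}.
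\end{equation}

\begin{defn}
A \emph{block} with $q\ge1$ inputs and $p\ge1$ outputs is an operator $B:L^2(\bR^q)\to L^2(\bR^p)$ with two properties. It commutes with translations. Its restriction to a pair of unit lattice cubes has norm at most $Ce^{-cR}$, where $R$ is the diameter of the set of the $p+q$ coordinates of their centres. The block is \emph{analytic} if $B(\theta)$ extends analytically to $|\theta|<1/10$ with the same bound. A \emph{cluster operator} on $\cF_N$ is a finite linear combination of symmetrized tensor products of analytic blocks.
\end{defn}

A tensor product of blocks is local, because each block has at least one input and one output. Cluster operators form a $*$-algebra. Indeed, in the composition of two tensor products, each connected group of blocks is again a block.

\subsection{The Gram Operators}
Define forms $u_l$ by the formal power series
$$
\mathcal U(f)=\log\bE_\lambda\wick{e^{\phi(f)}}=\sum_{l\ge1}\frac{u_l(f^{\otimes l})}{l!}.
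$$
By \eqref{moments}, $e^{\mathcal U(f)}$ is the expectation of $\exp\big(-\lambda\sum_\square\sum_{l\ge1}(f^{\otimes l},\nabla^lV_\square)/l!\big)$. Taking logarithms gives
\begin{equation}\label{ul}
u_l(F)=\sum_\pi(-\lambda)^{|\pi|}\sum_{(\square_b)}\Big(F,\kappa_\lambda\big(\nabla^{|b|}V_{\square_b}\,;\,b\in\pi\big)\Big).
\end{equation}
The polynomials $[\phi^{\otimes q}](F)$ are generated by $[e^{\phi(f)}]=\wick{e^{\phi(f)}}\,e^{-\mathcal U(f)}$. They have mean zero, and
\begin{equation}\label{generating}
\bE_\lambda[e^{\phi(f)}][e^{\phi(f')}]=\exp\big((f,f')+\mathcal U(f+f')-\mathcal U(f)-\mathcal U(f')\big).
\end{equation}
The precise meaning of \eqref{Jintro} is $JF=\widehat X$ with $X=(q!)^{-1/2}[\phi^{\otimes q}](\iota_0^{\otimes q}F)$, at first for exponentially decaying $F$. We put $G^t=J^*T^tJ$ on $\cF_N$.

\begin{prop}\label{prop-Gram}
For $t=0,1,2$ the operator $G^t$ is local. There are cluster operators $G_i^t$ such that, for every $K\ge1$,
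$$
G^t=T_0^t+\sum_{1\le i<K}\lambda^iG_i^t+O(\lambda^K)
$$
in operator norm.
\end{prop}

\begin{proof}
By \eqref{generating}, $G^t$ is a fixed finite linear combination of symmetrized tensor products. Their factors are $e^{-t\omega}$ and the operators $B_{p,q}$, $p,q\ge1$, defined by
$$
\langle F,B_{p,q}F'\rangle=u_{p+q}\big(\iota_0^{\otimes p}\bar F\otimes\iota_t^{\otimes q}F'\big).
$$
Apply Lemma \ref{lem-cumulant} to \eqref{ul}. Each cumulant there is a tensor supported in the squares $\square_b$. By (F4), $\|e_\square\iota_t1_{[i,i+1)}\|\le Ce^{-c\dist(\square,(t,i))}$. Summing over the squares shows that $B_{p,q}$ is a block of size $O(\lambda)$, and that its Taylor remainder of order $K$ is a block of size $O(\lambda^K)$.

It remains to prove analyticity. For $e^{-t\omega}$ it follows from \eqref{omega}. By Wick's theorem, a Taylor coefficient of $\langle F,B_{p,q}F'\rangle$ is a finite linear combination of connected Feynman integrals
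\begin{equation}\label{graph}
\int\prod_{\text{lines }ab}\cC(y_a-y_b)\;w(y)\,dy_1\cdots dy_v ,
\end{equation}
with no line from a vertex to itself. Here $w$ is a diagonal restriction of $(\cC\iota_0)^{\otimes p}\bar F\otimes(\cC\iota_t)^{\otimes q}F'$. We dilate, and substitute $y^1\to e^\theta y^1$. Up to a power of $e^\theta$, lines and external legs become
$$
\frac1{2\pi}K_0\Big(\sqrt{(y^0)^2+e^{2\theta}(y^1)^2}\Big),\qquad f\mapsto(2\omega_\theta)^{-1/2}e^{-|y^0-t|\omega_\theta}f ,
$$
where $K_0$ is the modified Bessel function. Both are analytic for $|\theta|<1/10$. The first is bounded by $K_0(|y|/2)$. By \eqref{omega}, the second maps $L^2(\bR)$ into $H^1(\bR^2)$, and it still does so after conjugation by $e^{\pm cy^1}$ and multiplication by $e^{c|y^0|}$.

Let $F,F'$ be supported in unit cubes. On a product of unit squares, the product of the lines has an $L^2$ norm which decays exponentially in the diameter. By (F3), the $L^2$ norm of $w$ is at most $C\|F\|\|F'\|$ times a factor decaying exponentially in the length of each leg. Cauchy--Schwarz and summation over the squares show that \eqref{graph} is an analytic block.
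\end{proof}

In particular $G^0=1+O(\lambda)$. So $J$ extends to an isomorphism from $\cF_N$ onto a closed subspace $\cH_N\subset\Omega^\perp$. Let $\Pi_N$ be the orthogonal projection onto $\cH_N$.

\subsection{Normal Form Transformation}
On Fock space put $\phi^-(x)=\int e^{\ri kx}a(k)(4\pi\omega)^{-1/2}dk$ and $\phi^+=(\phi^-)^*$, and let
$$
V^{p,q}=a_{p+q}\binom{p+q}{p}\int\phi^+(x)^p\phi^-(x)^q\,dx .
$$
By the \emph{kernel} of such an operator we mean its momentum kernel without the delta function of the total momentum.

\begin{thm}\label{thm-normal}
Let $N\ge1$ and $K\ge3$. There is a unitary $W:\cF_N\to\cH_N$ with $W=J+O(\lambda)$ such that
$$
W^*TW=L+O(\lambda^K),\qquad L=T_0+\sum_{1\le i<K}\lambda^iL_i .
$$
The $L_i$ are self-adjoint cluster operators with the following properties.

(i) $L_1=\sum_{p,q\ge1}L^{p,q}$, where $L^{p,q}$ replaces $q$ particles by $p$ through a single block and applies $e^{-\omega}$ to the others. Unless $\{p,q\}$ is $\{1,2\}$ or $\{1,3\}$,
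\begin{equation}\label{Lpq}
L^{p,q}=-\int_0^1T_0^{1-s}V^{p,q}T_0^s\,ds .
\end{equation}
In particular $L^{1,1}=0$.

(ii) The kernels of $L^{1,2}(\theta)$ and $L^{1,3}(\theta)$ are bounded and analytic in a strip around the real momenta, and they vanish at zero momenta.

(iii) If $P$ is even, each $L_i$ preserves the parity of the particle number.
\end{thm}

\begin{proof}
We have $\mathcal U(f)=-\lambda\int P(\cC f)+O(\lambda^2)$. Let $\mathsf e$ and $\mathsf e'$ be the total energies entering and leaving a vertex. By \eqref{generating}, $G_1^t$ is obtained from $-\sum_{p,q\ge1}V^{p,q}$ by applying $e^{-t\omega}$ to the other particles and multiplying the kernel by
$$
\int_\bR e^{-|s|\mathsf e'-|t-s|\mathsf e}\,ds=\frac{e^{-t\mathsf e}+e^{-t\mathsf e'}}{\mathsf e+\mathsf e'}+\int_0^te^{-s\mathsf e'-(t-s)\mathsf e}\,ds .
$$
The first order term of $(G^0)^{-1/2}G^1(G^0)^{-1/2}$ is $G_1^1-\frac12(G_1^0T_0+T_0G_1^0)$. The fractions cancel in this difference. What remains is the sum of the operators \eqref{Lpq} over all $p,q\ge1$.

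For $q=2,3$, let $b_q$ be the kernel of the term $(1,q)$ of this sum. Let $\mathsf S_q$ replace $q$ particles by one, with kernel $-b_q/(e^{-1}-e^{-q})$, and leave the others unchanged. Put
$$
\mathsf S=\sum_{q=2,3}(\mathsf S_q-\mathsf S_q^*),\qquad W=J(G^0)^{-1/2}e^{\lambda\mathsf S}.
$$
The expansion of $W^*TW$ follows from Proposition \ref{prop-Gram}. Conjugation by $e^{\lambda\mathsf S}$ adds $[T_0,\mathsf S]$ at first order. This changes only the terms $(1,q)$ and $(q,1)$ with $q=2,3$, and it replaces $b_q$ by
$$
b_q\Big(1-\frac{e^{-\mathsf e'}-e^{-\mathsf e}}{e^{-1}-e^{-q}}\Big).
$$
At zero momenta $\mathsf e'=1$ and $\mathsf e=q$. Together with \eqref{omega}, this gives (ii). If $P$ is even, then $b_2=0$ and $u_l=0$ for odd $l$, which gives (iii).
\end{proof}

\section{Isolation of the Resonance}\label{Sec-resonance}
In this section and the next we fix $n\ge2$, $K\ge3$ and $N\ge n+\deg P$.

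\subsection{Zero Total Momentum}
Let $\cK_q$ be the space of symmetric functions on $\bR^q$ that are invariant under common translations, with $\|u\|^2=\int|u(0,x_2,\dots,x_q)|^2dx_2\cdots dx_q$. Put $\cK=\bigoplus_{q=1}^N\cK_q$. With $\underline x=\min_ix_i$ as the remaining coordinate, $\cF_N=L^2(\bR;\cK)$.

A local operator acts on every function with $\sup_S\|1_Su\|<\infty$. If it commutes with translations, the Fourier transform in $\underline x$ turns it into the direct integral of the operators $A[p]=e^{-\ri p\underline x}Ae^{\ri p\underline x}$ on $\cK$. Since the minimum of a set is Lipschitz for the Hausdorff distance,
\begin{equation}\label{fibre}
\|A[p]-A[0]\|\le C|p| .
\end{equation}
On $\cK$ we define $1_S$ after translating each configuration so that $\underline x=0$. The sets that occur in $\cK_q$ form the family
$$
\cS_q=\{S\subset\bZ:\ \min S=0,\ |S|\le q\}.
$$
The operator $A[0]$ is again local, and Lemma \ref{lem-algebra} holds on $\cK$. Until the end of Section \ref{Sec-asymptotic} we write $A$ for $A[0]$. Dilations act on $\cK_q$ by $D_\theta u(x)=e^{(q-1)\theta/2}u(e^\theta x)$, and this is consistent with the notation $A(\theta)$.

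Let $Q_-$, $Q_0$ and $Q_+$ project onto fewer than $n$, exactly $n$, and more than $n$ particles. On $\cK_n$ let $\sigma_q$ be multiplication by $d(S,\cS_q)$. It measures the distance to the configurations with at most $q$ distinct points. Directly from the definitions,
\begin{equation}\label{collision}
\|Au\|\le C\|e^{-c\sigma_q}u\|,\qquad u\in\cK_n,
\end{equation}
in each of two cases:
\begin{itemize}
\item $A$ is local and its range has at most $q$ particles;
\item $A$ is a tensor product of blocks, one of which has $n-q+1$ inputs.
\end{itemize}
We put
$$
U=\tau_0^{-1}Q_0T_0(\theta)Q_0,\qquad\sfV=\tau_0^{-1}Q_0L_1(\theta)Q_0 .
$$
Since $L^{1,1}=0$, there is a local operator $\sfV'$ with
\begin{equation}\label{Vfactor}
\sfV=e^{-c\sigma_{n-1}}\,\sfV'\,e^{-c\sigma_{n-1}} .
\end{equation}

For $u\in\cK_n$ let $u_{(\lambda)}(x)=\lambda^{(n-1)/2}u(\lambda x)$. We call this unitary map the \emph{rescaling}. Let $F_\theta=(D_\theta\psi_n)_{(\lambda)}$, which is analytic in $\theta$. Finally, put
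$$
\sfh(\theta)=\lambda^{-2}\big(1-\tau_0^{-1}L(\theta)\big),
$$
and let $\sfh^c(\theta)$ be its compression to the range of $Q_0+Q_+$. In $\sfh^c$ all decay channels are closed.

\subsection{The Threshold Limit}

\begin{prop}\label{prop-resonance}
There are $m_2\in\bR$, depending only on $P$, and $\beta,\delta>0$ with the following properties. Put $E_*=nm_2+E_n$ and $\theta=\ri\beta$, and let $\mathbb D$ be the disc $|E-E_*|\le\delta$.

(a) The spectrum of $\sfh(\theta)$ in $\mathbb D$ is one simple eigenvalue $E_\lambda$, and $E_\lambda\to E_*$. It has an eigenvector $\Phi$ with $\|\Phi-F_\theta\|\to0$.

(b) $\sfh^c(\bar\theta)$ has a real eigenvalue $E_\lambda^c\to E_*$, with an eigenvector $\Phi^c$ such that $\|\Phi^c-F_{\bar\theta}\|\to0$.

(c) $\im E_\lambda\le0$. For $E\in\mathbb D$ with $\im E>0$,
\begin{equation}\label{pole}
\langle F_0,(\sfh(0)-E)^{-1}F_0\rangle=\frac{Z_\lambda}{E_\lambda-E}+b_\lambda(E),
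\end{equation}
where $Z_\lambda\to1$, and $b_\lambda$ is analytic and tends to zero uniformly in $\mathbb D$.
\end{prop}

\begin{proof}
\textbf{(Step 1: the limit operator.)} The eigenvalue $E_n$ of $h_n$ on $\cK_n$ is simple and isolated; see Appendix \ref{app}. Choose $\delta$ so that the rest of the spectrum is at distance at least $2\delta$. Let $\mathcal Z$ be the union of the circle $|E-E_n|=\delta$ and the half-line $E_n+\ri[\delta,\infty)$. On $\mathcal Z$ the resolvent of $h_n$ is uniformly bounded from $H^{-1}$ to $H^1$. The dilated operator
$$
h_n(\theta)=-\tfrac12e^{-2\theta}\sum_i\partial_i^2-ge^{-\theta}\sum_{i<l}\delta(x_i-x_l)
$$
differs from $h_n$ by $O(\theta)$ as a map from $H^1$ to $H^{-1}$. So we can fix $\beta<1/10$, with $(n+1)\tan\beta<1$, such that $\mathcal Z$ lies in the resolvent set of $h_n(\theta)$ for all $|\theta|\le\beta$. The spectrum inside the circle is then the simple eigenvalue $E_n$, with eigenvector $D_\theta\psi_n$.

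\textbf{(Step 2: reduction to $n$ particles.)} We treat two cases together. For $\sfh$ we take $\theta=\ri\beta$ and $Q=Q_-+Q_+$. For $\sfh^c$ we take any $|\theta|\le\beta$ and $Q=Q_+$, and all estimates are uniform in $\theta$.

In both cases $T_0(\theta)-\tau_0$ is invertible on the range of $Q$. To see this, note that on $\cK_q$ the operator $T_0(\theta)$ is the Fourier multiplier $e^{-\mathcal E}$ with $\mathcal E=\sum_i\omega_\theta(k_i)$. For $q>n$ its norm is at most $e^{-q}$. For $q<n$ and $\theta=\ri\beta$ we have $-\beta\le\arg\mathcal E\le0$, and $\mathcal E$ is real only when all $k_i$ vanish. By the choice of $\beta$, the equation $e^{-\mathcal E}=e^{-n}$ would force $\mathcal E=n$, and then $q=n$. Also $e^{-\mathcal E}\to0$ as $|k|\to\infty$.

Write $\zeta=\tau_0(1-\lambda^2E)$, so that $\sfh-E=-\lambda^{-2}\tau_0^{-1}(L-\zeta)$. By Lemma \ref{lem-algebra} there is $\epsilon_0>0$ such that $Q(L(\theta)-\zeta)Q$ has a local inverse whenever $\lambda^2|E|\le2\epsilon_0$. The Schur complement of $\sfh(\theta)-E$ on $\cK_n$ is $h^\lambda-E$, where
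\begin{equation}\label{Schur}
h^\lambda=\lambda^{-2}(1-U)-\lambda^{-1}\sfV-A
\end{equation}
and $A=A(\lambda,E)$ is local. For bounded $E$,
$$
A=A_0+O(\lambda),\qquad\tau_0A_0=Q_0\big(L_2+L_1Q(\tau_0-T_0)^{-1}QL_1\big)Q_0 ,
$$
with all operators dilated. The off-diagonal parts of $L$ are $O(\lambda)$. So if $(h^\lambda-E)^{-1}$ is bounded uniformly in $\lambda$, then
\begin{equation}\label{Schur2}
(\sfh(\theta)-E)^{-1}=(h^\lambda-E)^{-1}\oplus0+O(\lambda).
\end{equation}

\textbf{(Step 3: convergence.)} The operator $\mathsf t=\lambda^{-2}(1-U)$ is a Fourier multiplier. By \eqref{omega},
\begin{equation}\label{sector}
c\lambda^{-2}\min(|k|^2,1)\le\re\mathsf t(k)\le|\mathsf t(k)|\le C\lambda^{-2}\min(|k|^2,1).
\end{equation}
We need a trace inequality. If $R\ge1$ and a multiplier satisfies $|\mathsf m(k)|^2\le C(R^2+\lambda^{-2}\min(|k|^2,1))^{-1}$, then
\begin{equation}\label{trace}
\|e^{-c\sigma_{n-1}}\mathsf m\|^2\le C(\lambda/R+\lambda^2).
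\end{equation}
Indeed, the part $|k|>1$ has norm $O(\lambda)$. For the rest, bound the weight by $C\sum_{i<l}e^{-c|x_i-x_l|}$. For each pair, use the Hilbert--Schmidt norm in the variable $x_i-x_l$ with the other momenta fixed. Its square is at most $C\int(R^2+\lambda^{-2}k^2)^{-1}dk\le C\lambda/R$.

Put $r=(\mathsf t+1)^{-1/2}$. After rescaling, $r$ converges in norm to $r_0=(1+\frac12e^{-2\theta}|k|^2)^{-1/2}$. We claim that, again after rescaling and in norm,
\begin{equation}\label{Vlimit}
-\lambda^{-1}r\sfV r\longrightarrow-ge^{-\theta}\,r_0\sum_{i<l}\delta(x_i-x_l)\,r_0 .
\end{equation}
By \eqref{Vfactor} and \eqref{trace}, cutting off the rescaled momenta at $R$ on both sides changes the left side by $O(R^{-1/2}+\lambda^{1/2})$. It changes the right side by $O(R^{-1/2})$. On bounded rescaled momenta we use \eqref{Lpq}. The rescaled kernel of $\lambda^{-1}L^{q,q}$ is $O(\lambda^{q-2})$, so only $q=2$ survives. For $q=2$ the kernel converges uniformly to its value at zero momenta. There $V^{2,2}$ agrees with $3a_4\sum_{i<l}\delta(x_i-x_l)$. This proves \eqref{Vlimit}.

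Next consider $A_0$. The part that passes through $Q_-$ satisfies \eqref{collision} with $q=n-1$. By \eqref{trace}, its product with $r$ tends to zero. The rest of $\tau_0A_0$ is the geometrically convergent series of cluster operators
$$
Q_0\Big(L_2+\sum_{s\ge0}\tau_0^{-s-1}L_1Q_+T_0^sL_1\Big)Q_0 .
$$
A tensor product in this series that contains a block with two or more inputs is negligible for the same reason. In every other product all blocks have one input and one output. These products add up to a bounded continuous Fourier multiplier.

Because $a_2=0$, there is no one-to-one block of first order. So in each of these products both powers of $\lambda$ belong to the same particle, and the other $n-1$ particles propagate freely. The value of the multiplier at zero momenta is therefore $ne^{-(n-1)}\alpha$. Here $\alpha$ is the value of the same series for $n=1$, that is, the second order correction to the one-particle eigenvalue $e^{-1}$. The number $\alpha$ is real and independent of $N$. It is independent of $\theta$ because dilations act trivially on $\cK_1$. With $m_2=-e\alpha$, we obtain $\|(A_0+nm_2)r\|\to0$.

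We conclude that
$$
r(h^\lambda-E)r=1-r\big(\lambda^{-1}\sfV+A+E+1\big)r
$$
converges in norm, after rescaling, to $r_0(h_n(\theta)+nm_2-E)r_0$. By \eqref{Schur2}, the rescaled resolvents of $\sfh(\theta)$ and $\sfh^c(\theta)$ converge in norm to $(h_n(\theta)+nm_2-E)^{-1}\oplus0$, uniformly on compact subsets of $nm_2+\mathcal Z$.

The Riesz projections for $\partial\mathbb D$ therefore converge and have rank one. Applying them to $F_\theta$ and $F_{\bar\theta}$ gives (a) and (b), except for the reality of $E^c_\lambda$. The eigenvalue of $\sfh^c(\theta)$ is analytic in $|\theta|\le\beta$. For real $\theta$ it is real and constant, because $\sfh^c(\theta)$ is then unitarily equivalent to the self-adjoint operator $\sfh^c(0)$. Hence it is real for all $\theta$.

\textbf{(Step 4: continuation.)} Let $\theta=\ri\beta$ and $E=E_*+\ri y$ with $\delta\le y\le\epsilon_0\lambda^{-2}$. We show that $\sfh(\theta)-E$ is invertible. For large $y$, \eqref{sector} gives $|\mathsf t-E|\ge c(y+|\mathsf t|)$. With $r'=(\mathsf t-E)^{-1/2}$, \eqref{trace} then yields
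$$
\|r'(\lambda^{-1}\sfV+A)r'\|\le C(y^{-1/2}+\lambda)<1 .
$$
Bounded values of $y$ are covered by Step 3.

At the top of this segment, $\zeta=\tau_0(1-\ri\epsilon_0)+O(\lambda^2)$. This point stays away from the spectrum of $T_0(\theta')$ for all $\theta'\in[0,\ri\beta]$, because every spectral point of modulus at least $\tau_0/e$ has non-negative imaginary part. For $E$ near the top, the function
$$
\theta'\mapsto\langle F_{\bar\theta'},(\sfh(\theta')-E)^{-1}F_{\theta'}\rangle
$$
is thus analytic near $[0,\ri\beta]$. It is constant for real $\theta'$, so its values at $0$ and $\ri\beta$ agree. This identity continues in $E$ down the segment and into the upper half of $\mathbb D$.

At $\theta'=\ri\beta$ the function is meromorphic in $\mathbb D$, with at most a simple pole at $E_\lambda$. On $\partial\mathbb D$ it converges to $(E_*-E)^{-1}$. Cauchy's formula gives $Z_\lambda\to1$, and the maximum principle gives $b_\lambda\to0$. The left side of \eqref{pole} has no pole in the upper half-plane, so $\im E_\lambda\le0$.
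\end{proof}

Let $\varphi=Q_0\Phi$. Step 2 shows that
\begin{equation}\label{eigen}
\varphi=U\varphi+\lambda\sfV\varphi+\lambda^2A_1\varphi,\qquad\Phi-\varphi=\lambda A_2\varphi,
\end{equation}
with local operators $A_1,A_2$. The same holds for $\Phi^c$, with $\bar\theta$ in place of $\theta$.

\section{Asymptotic Behavior}\label{Sec-asymptotic}

\subsection{Asymptotics of the Eigenvector}
To control traces of $\varphi$ we use an envelope that varies on the scale $1/\lambda$. For a translation invariant function $u$ of $n$ variables, not necessarily symmetric, put
$$
u^*(S)=\sup_{S'\in\cS_n}e^{-\epsilon\lambda d(S,S')}\|1_{S'}u\|,\qquad\|u\|_Y^2=\sum_{S\in\cS_n}u^*(S)^2 .
$$
Here $\epsilon>0$ is a small constant. Local operators are bounded on $Y$. We also have
\begin{equation}\label{Yscale}
\|u\|_Y\le C\lambda^{-(n-1)/2}\|u\|,\qquad\|u_{(\lambda)}\|_Y\le C\sup_x\big(1+\max_{i,l}|x_i-x_l|\big)^n|u(x)| .
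\end{equation}

\begin{lem}\label{lem-Y}
For $1\le q\le n$ and integers $1\le s\le2\lambda^{-2}$,
\begin{gather}
\|e^{-c\sigma_q}u\|\le C\lambda^{(n-q)/2}\|u\|_Y,\label{Y1}\\
\|U^su\|_Y\le C\|u\|_Y,\qquad\|U^s\sfV u\|_Y\le Cs^{-1/2}\|u\|_Y,\label{Y2}\\
\|U^su\|_Y\le C(\lambda^2s)^{-(n-1)/2}\|u\|.\label{Y3}
\end{gather}
If $U^s$ is replaced by $\partial_iU^s$ in \eqref{Y2}, both bounds gain a factor $s^{-1/2}$.
\end{lem}

\begin{proof}
A ball of radius $R\ge1$ centred in $\cS_n$ contains at least $cR^{n-1}$ elements of $\cS_n$ and at most $CR^{q-1}$ elements of $\cS_q$. Summing first over the sets near a given element of $\cS_q$, we get
\begin{equation}\label{count}
\sum_{S'\in\cS_n}e^{-cd(S,S')/R}\,e^{-cd(S',\cS_q)}\le CR^{q-1}.
\end{equation}
Since $u^*$ varies slowly, $u^*(S')^2\le C\lambda^{n-1}\sum_{d(S,S')\le1/\lambda}u^*(S)^2$. Together with \eqref{count} for $R=1/\lambda$, this gives \eqref{Y1}.

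Consider the kernel of $e^{-s(\omega_\theta-1)}$. We shift the momentum contour by $\pm\ri/(4\sqrt s)$ and use \eqref{omega}. This bounds the kernel by $Cs^{-1/2}e^{-c|x|/\sqrt s}$ and its derivative by $Cs^{-1}e^{-c|x|/\sqrt s}$. Now take the product of $n$ such kernels and integrate over common translations. The result is
\begin{equation}\label{heat}
\|1_SU^s1_{S'}\|+\sqrt s\,\|1_S\partial_iU^s1_{S'}\|\le Cs^{-(n-1)/2}e^{-cd(S,S')/\sqrt s}.
\end{equation}
We choose $\epsilon$ small compared with the constant $c$ here. We then insert $\|1_{S'}u\|\le e^{\epsilon\lambda d(S,S')}u^*(S)$ and use \eqref{count} with $R=\sqrt s$. The choice $q=n$ gives the first bound in \eqref{Y2}. In view of \eqref{Vfactor}, the choice $q=n-1$ gives the second. The same argument applies with a derivative. Finally, \eqref{heat} implies
$$
(U^su)^*(S)\le Cs^{-(n-1)/2}\sum_{S'}e^{-\epsilon\lambda d(S,S')}\|1_{S'}u\|,
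$$
and Schur's test gives \eqref{Y3}.
\end{proof}

\begin{prop}\label{prop-vector}
We have $\|\varphi\|_Y\le C$, $\|\varphi-F_\theta\|_Y\to0$, and
\begin{equation}\label{gradient}
\|\varphi-U^2\varphi\|_Y+\|\partial_iU\varphi\|_Y\le C\lambda|\log\lambda| .
\end{equation}
The same statements hold for $Q_0\Phi^c$, with $\bar\theta$ in place of $\theta$.
\end{prop}

\begin{proof}
Iterating \eqref{eigen} gives the Duhamel formula
\begin{equation}\label{Duhamel}
\varphi=U^s\varphi+\sum_{0\le s'<s}U^{s'}(\lambda\sfV+\lambda^2A_1)\varphi .
\end{equation}
By \eqref{Y2}, for $1\le s\le\lambda^{-2}$,
\begin{equation}\label{modulus}
\|\varphi-U^s\varphi\|_Y\le C\lambda\sqrt s\,\|\varphi\|_Y .
\end{equation}
Take $s=\lceil\varepsilon^2\lambda^{-2}\rceil$ with $\varepsilon$ small. By \eqref{Y3}, $\|\varphi\|_Y\le C\varepsilon\|\varphi\|_Y+C_\varepsilon\|\varphi\|$. The left side is finite by \eqref{Yscale}, so $\|\varphi\|_Y\le C$.

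The kernel of $U^s$ has integral one and decays exponentially on the scale $\sqrt s$. The function $D_\theta\psi_n$ is Lipschitz, with exponentially decaying gradient. Hence \eqref{Yscale} gives $\|U^sF_\theta-F_\theta\|_Y\le C\varepsilon$. With \eqref{modulus} and \eqref{Y3}, we obtain
$$
\|\varphi-F_\theta\|_Y\le C\varepsilon+C_\varepsilon\|\varphi-F_\theta\| .
$$
Letting first $\lambda\to0$ and then $\varepsilon\to0$ proves the convergence.

The first term of \eqref{gradient} is bounded by \eqref{modulus} with $s=2$. For the second, apply $\partial_iU$ to \eqref{Duhamel} with $s=\lfloor\lambda^{-2}\rfloor$. Lemma \ref{lem-Y} bounds the result by
$$
C\lambda+C\sum_{1\le s'\le s}\big(\lambda/s'+\lambda^2/\sqrt{s'}\big)\le C\lambda|\log\lambda| .
$$
The proof for $Q_0\Phi^c$ is identical.
\end{proof}

\subsection{Asymptotics of the Width}
The sources of radiation are
$$
w=Q_-L(\theta)(Q_0+Q_+)\Phi,\qquad w^c=Q_-L(\bar\theta)\Phi^c .
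$$
By \eqref{collision} and \eqref{Y1},
\begin{equation}\label{vertex}
\|L^{p,q}(\theta)u\|\le C\lambda^{(q-1)/2}\|u\|_Y,\qquad u\in\cK_n .
\end{equation}

\begin{lem}\label{lem-source}
We have $w=\lambda L^{2,j}(\theta)F_\theta+o(\lambda^{(j+1)/2})$ and $w^c=\lambda L^{2,j}(\bar\theta)F_{\bar\theta}+o(\lambda^{(j+1)/2})$.
\end{lem}

\begin{proof}
We give the proof for $w$; the other case is the same. By \eqref{eigen},
$$
w=\lambda\sum_{p<q}L^{p,q}(\theta)\varphi+\lambda^2A_3\varphi
$$
with $A_3$ local. The range of $A_3$ has at most $n-j+2$ particles. For even $P$ this uses Theorem \ref{thm-normal}(iii). By \eqref{collision} and \eqref{Y1}, the last term is $O(\lambda^{(j+2)/2})$. By \eqref{vertex}, so are the terms with $q>j$.

The remaining pairs $(p,q)$ are $(1,2),(1,3),(2,3)$ if $j=3$, and $(1,3),(2,4)$ if $j=4$. In the term $(2,j)$ we may replace $\varphi$ by $F_\theta$, by \eqref{vertex} and Proposition \ref{prop-vector}.

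Now let $q\in\{2,3\}$, and let $b(k_1,\dots,k_q)$ be the kernel of the $q$-to-one block in $L^{1,q}(\theta)U$. By Theorem \ref{thm-normal}(ii), $b$ is analytic and exponentially decaying in a strip, and $b(0)=0$. Hence $b=\sum_ik_ib^{(i)}$, with each $b^{(i)}$ analytic and exponentially decaying in a strip. To see this, divide $b-e^{-k_1^2}b|_{k_1=0}$ by $k_1$, and repeat for $b|_{k_1=0}$ in the other variables. Each $b^{(i)}$ is the kernel of a block with $q$ inputs. So \eqref{collision}, \eqref{Y1} and \eqref{gradient} give
$$
\lambda\|L^{1,q}(\theta)\varphi\|\le C\lambda^{(q+1)/2}\Big(\|\varphi-U^2\varphi\|_Y+\sum_i\|\partial_iU\varphi\|_Y\Big)\le C\lambda^{(q+3)/2}|\log\lambda| .
$$
In all the cases listed $q\ge j-1$, so this is $o(\lambda^{(j+1)/2})$.
\end{proof}

\begin{prop}[Fermi's golden rule]\label{prop-width}
Let $\tau=\tau_0(1-\lambda^2E_\lambda)$. Then $\im\tau=\frac12\tau_0(\gamma_n+o(1))\lambda^{j+1}$.
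\end{prop}

\begin{proof}
Put $\tau^c=\tau_0(1-\lambda^2E^c_\lambda)$, which is real. Applying $Q_-$ to the equation $L(\theta)\Phi=\tau\Phi$ gives $Q_-\Phi=(\tau-Q_-L(\theta)Q_-)^{-1}w$. Now pair the same equation with $\Phi^c$ and use $L(\theta)^*=L(\bar\theta)$. This gives the exact identity
\begin{equation}\label{flux}
(\tau-\tau^c)\langle\Phi^c,\Phi\rangle=\big\langle w^c,(\tau-Q_-L(\theta)Q_-)^{-1}w\big\rangle .
\end{equation}
On the left, $\langle\Phi^c,\Phi\rangle\to\langle F_{\bar\theta},F_\theta\rangle=1$. On the right, the inverse converges in norm to $(\tau_0-T_0(\theta))^{-1}Q_-$. By Lemma \ref{lem-source} and \eqref{vertex},
$$
\tau-\tau^c=\lambda^{j+1}\big(\mathcal B_\lambda(D_{\bar\theta}\psi_n,D_\theta\psi_n)+o(1)\big),
$$
where
$$
\mathcal B_\lambda(u,u')=\lambda^{1-j}\big\langle L^{2,j}(\bar\theta)u_{(\lambda)},(\tau_0-T_0(\theta))^{-1}L^{2,j}(\theta)u'_{(\lambda)}\big\rangle .
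$$
If $n<j$, then $\mathcal B_\lambda=0$ and $\gamma_n=0$, and we are done. Let $n\ge j$. We claim that
\begin{equation}\label{Blimit}
\mathcal B_\lambda(u,u')\longrightarrow e^{(1-j)\theta}\,\Xi\;\frac{n!}{(n-j)!}\int(\bar uu')(0,\dots,0,x_{j+1},\dots,x_n)\,dx_{j+1}\cdots dx_n ,
\end{equation}
where
$$
\Xi=2^{1-j}\binom{j+2}{2}^2a_{j+2}^2\,e^{j-n}\int_{e^{-\theta}\bR}\frac{e^{-j}-e^{-2\omega(k)}}{(2\omega(k)-j)^2}\,\frac{dk}{8\pi\omega(k)^2}.
$$
By \eqref{vertex}, $\mathcal B_\lambda$ is bounded, uniformly in $\lambda$, for the weighted supremum norm in \eqref{Yscale}. In that norm, $D_\theta\psi_n$ and $D_{\bar\theta}\psi_n$ are limits of symmetric Schwartz functions of the relative coordinates with compactly supported Fourier transform. So it is enough to prove \eqref{Blimit} for such $u,u'$.

For these functions all incoming momenta are $O(\lambda)$. The two created particles have momenta $\pm k+O(\lambda)$, and by \eqref{Lpq} their amplitude converges in $L^2(dk)$. A contraction of a created particle with one of the other $n-j$ particles requires $k=O(\lambda)$, so such terms vanish in the limit. Apart from the factor $\binom{j+2}{2}^2a_{j+2}^2$, the limit consists of the following factors.
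\begin{itemize}
\item The two contractions of the created pair give $2\,dk/(8\pi\omega_\theta^2)$.
\item The operators $\phi^-(x)^j$ give $2^{-j}n!/(n-j)!$ times the integral in \eqref{Blimit}.
\item Each of the two integrals in \eqref{Lpq} gives $e^{j-n}(e^{-j}-e^{-2\omega_\theta})/(2\omega_\theta-j)$.
\item The resolvent gives $e^{n-j}(e^{-j}-e^{-2\omega_\theta})^{-1}$.
\item Dilation multiplies each of the two kernels by $e^{-j\theta/2}$.
\end{itemize}
Taking $e^{-\theta}k$ as the new variable proves \eqref{Blimit}.

For $u=D_{\bar\theta}\psi_n$ and $u'=D_\theta\psi_n$, the integral in \eqref{Blimit} is $e^{(j-1)\theta}$ times its value at $\theta=0$. Hence $\tau-\tau^c=\lambda^{j+1}(\Xi\,I_{n,j}+o(1))$, with $I_{n,j}$ as in Lemma \ref{lem-corr}. On the contour in $\Xi$ we have $\im\omega\le0$. Rotating it back to the real axis therefore produces $(2\omega-j-\ri0)^{-1}$. The imaginary part of the integral is
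$$
\pi e^{-j}\int_\bR\delta(2\omega-j)\frac{dk}{8\pi\omega^2}=\frac{e^{-j}}{2j\sqrt{j^2-4}} .
$$
Consequently
$$
\frac{2\im\tau}{\tau_0\lambda^{j+1}}\longrightarrow\frac{2^{1-j}\binom{j+2}{2}^2a_{j+2}^2}{j\sqrt{j^2-4}}\;(3|a_4|)^{j-1}\big((j-1)!\big)^2\binom{n+j-1}{2j-1}.
$$
For $j=3$ and $j=4$ this is \eqref{gamma}.
\end{proof}

\section{Error Estimates}\label{Sec-error}
We now compare $L$, acting on $\cF_N$, with the exact operator $T$ on $\cH$.

\begin{lem}\label{lem-leak}
Let $q,K\ge1$ and $q'=q+2K\deg P$. Then $\|(1-\Pi_{q'})T\Pi_q\|\le C\lambda^K$.
\end{lem}

\begin{proof}
Let $F\in1_S\cF_q$ be a unit vector. Then $TJF=\widehat X$, where $X$ is a linear combination of the polynomials $[\phi^{\otimes l}](\iota_1^{\otimes l}F_l)$. The kernels of $X$ are obtained by contracting some variables of $\iota_1^{\otimes l}F_l$ with the forms $u_i$. By \eqref{ul} and Lemma \ref{lem-cumulant}, these forms have norm at most $CR^C$ on kernels supported within distance $R$ of $\{0\}\times S$. With (F4), this gives $X=O_{\{0\}\times S}(1)$.

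By Lemma \ref{lem-local}(c), $\widehat X$ is within $C\lambda^{2K}$ of a vector $\widehat{X'}$, where $X'$ is a time-zero polynomial of degree at most $q'$ with exponentially decaying kernels. The passage from $\wick{\phi^{\otimes l}}$ to $[\phi^{\otimes l}]$ is triangular in the degree, so $\widehat{X'}\in\mathbb C\Omega\oplus\cH_{q'}$. Since $TJF\perp\Omega$, we obtain
\begin{equation}\label{leakS}
\|(1-\Pi_{q'})TJ1_S\|\le C\lambda^{2K}\qquad\text{on }\cF_q,\text{ uniformly in }S .
\end{equation}

To sum over $S$, consider $\mathcal D=J^*T(1-\Pi_{q'})TJ$ on $\cF_q$. It is the compression to $\cF_q$ of $G^2-G^1(G^0)^{-1}G^1$, where the Gram operators are taken on $\cF_{q'}$. So $\mathcal D$ is local, by Proposition \ref{prop-Gram} and Lemma \ref{lem-algebra}. By \eqref{leakS}, $\|1_S\mathcal D1_{S'}\|\le C\lambda^{4K}$ for all $S,S'$. Lemma \ref{lem-algebra} gives $\|\mathcal D\|\le C\lambda^{2K}$, which is the claim.
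\end{proof}

\begin{prop}\label{prop-error}
For every $K\ge3$ there is $N\ge n+\deg P$ such that, for all unit vectors $\psi\in\cH_n$ and all $\chi\in C_c^3((\tau_0/2,1))$,
$$
\big|\langle\psi,\chi(T)\psi\rangle-\langle W^*\psi,\chi(L)W^*\psi\rangle\big|\le C\lambda^K\|\chi\|_{C^3}.
$$
\end{prop}

\begin{proof}
Put $q_i=n+2+2iK\deg P$ and $N=q_{K+1}$. Let $T_N=\Pi_NT\Pi_N$ and $\Pi^i=\Pi_N-\Pi_{q_i}$. We have $W^*TW=T_0+O(\lambda)$, and $W^*\Pi_qW$ differs by $O(\lambda)$ from the projection onto $\cF_q$. Therefore
\begin{equation}\label{blocks}
\|\Pi^iT\Pi^i\|\le e^{-n-3}+C\lambda\le\tau_0/4,\qquad\|\Pi^iT\Pi_{q_i}\|\le C\lambda .
\end{equation}

Let $\zeta\notin\bR$ with $|\zeta|\ge\tau_0/2$. Put $v=(T_N-\zeta)^{-1}\psi$ and $\alpha_i=\|\Pi^iv\|$. Since $\Pi^i\psi=0$, we have $\zeta\Pi^iv=\Pi^iTv$. Decompose
$$
v=\Pi^iv+(\Pi_{q_i}-\Pi_{q_{i-1}})v+\Pi_{q_{i-1}}v .
$$
By \eqref{blocks} and Lemma \ref{lem-leak},
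$$
\tfrac12\tau_0\alpha_i\le\tfrac14\tau_0\alpha_i+C\lambda\alpha_{i-1}+C\lambda^K\|v\|,\qquad1\le i\le K .
$$
Hence $\alpha_K\le C\lambda^K\|v\|$. One more use of Lemma \ref{lem-leak} gives
$$
\|(T-\zeta)v-\psi\|=\|(1-\Pi_N)Tv\|\le\|(1-\Pi_N)T\Pi_{q_K}\|\,\|v\|+\alpha_K\le C\lambda^K\|v\| .
$$
It follows that $\|(T-\zeta)^{-1}\psi-(T_N-\zeta)^{-1}\psi\|\le C\lambda^K|\im\zeta|^{-2}$. By Theorem \ref{thm-normal} and the resolvent identity, replacing $T_N$ by $WLW^*$ costs an error of the same size.

An analytic function bounded by $\varepsilon(\im\zeta)^{-2}$ has a boundary value whose action on $\chi$ is at most $C\varepsilon\|\chi\|_{C^3}$; see \cite[Theorem 3.1.11]{Ho} and its proof. Stone's formula now gives the claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $K=3\ell+1$ and choose $N$ by Proposition \ref{prop-error}. Introduce the energy variable $\nu$ by $1-\lambda^2E=e^{-\lambda^2\nu}$. On $\mathbb D$ this change of variable is conformal and within $O(\lambda^2)$ of the identity. Let $\nu_\lambda$ correspond to $E_\lambda$, and define
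$$
M-\tfrac{\ri}{2}\Gamma=n+\lambda^2\nu_\lambda,\qquad\text{so that}\qquad\tau=e^{-M+\ri\Gamma/2}.
$$
Proposition \ref{prop-resonance} gives $\Gamma\ge0$ and \eqref{mass}. Proposition \ref{prop-width} gives \eqref{width}.

Fix a smooth function $0\le\varrho\le1$ which is supported in $|\nu-E_*|\le\delta/2$ and equals $1$ near $E_*$. Define $\chi_t$ by
$$
\chi_t(e^{-n-\lambda^2\nu})=\varrho(\nu)\,e^{-\ri t(n+\lambda^2\nu)} .
$$
For $0\le t\le\lambda^{-\ell}$ we have $\|\chi_t\|_{C^3}\le C\lambda^{-3\ell}$. Since $W^*\Psi=\mathbf F+O(\lambda)$, Proposition \ref{prop-error} gives
$$
\langle\Psi,\chi_t(T)\Psi\rangle=\langle\mathbf F,\chi_t(L)\mathbf F\rangle+O(\lambda).
$$
Replacing the centre of mass by $\underline x$ in \eqref{state} changes $\mathbf F$ by $O(\eta/\lambda)$. After this change, the right side is the average of $\langle F_0,\chi_t(L[p])F_0\rangle$ against the density $\eta^{-1}|\hat f(p/\eta)|^2$. By \eqref{fibre} and Fourier inversion,
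$$
\|\chi_t(L[p])-\chi_t(L[0])\|\le C|p|\,\|\chi_t\|_{C^3}.
$$
Since $\eta\le\lambda^{3\ell+1}$, we obtain
\begin{equation}\label{reduction}
\langle\Psi,\chi_t(T)\Psi\rangle=\langle F_0,\chi_t(L[0])F_0\rangle+O(\lambda),\qquad0\le t\le\lambda^{-\ell}.
\end{equation}

We evaluate the right side with \eqref{pole}. In the variable $\nu$, and on the support of $\varrho$, the spectral measure of $F_0$ is
$$
\frac1\pi\im\frac{Z_\lambda}{\nu_\lambda-\nu-\ri0}\,d\nu+o(1)\,d\nu .
$$
The first term, regarded as a distribution on $\bR$, has Fourier transform $Z_\lambda e^{-\ri s\nu_\lambda}$ for $s>0$ and $\bar Z_\lambda e^{-\ri s\bar\nu_\lambda}$ for $s<0$. Write $\varrho(\nu)=\int\check\varrho(s')e^{\ri s'\nu}ds'$ and $s=\lambda^2t$. Since $Z_\lambda\to1$,
$$
e^{\ri nt}\langle F_0,\chi_t(L[0])F_0\rangle=\int\check\varrho(s')\,e^{-\ri(s-s')\re\nu_\lambda-|s-s'|\,|\im\nu_\lambda|}\,ds'+o(1).
$$
Replacing $|s-s'|$ by $s$ costs at most $|\im\nu_\lambda|\int|s'\check\varrho(s')|\,ds'$, which tends to zero. Also $\varrho(\re\nu_\lambda)=1$ for small $\lambda$. Hence, uniformly in $t\ge0$,
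\begin{equation}\label{exp}
\langle F_0,\chi_t(L[0])F_0\rangle=e^{-\ri tM-\Gamma t/2}+o(1).
\end{equation}

At $t=0$, \eqref{reduction} and \eqref{exp} say that $\langle\Psi,(1-\chi_0(T))\Psi\rangle\to0$. We have $\chi_t(T)=\chi_0(T)e^{-\ri tH}$ and $0\le\chi_0\le1$. So the cutoff can be removed from the left side of \eqref{reduction} with an error $o(1)$, uniformly in $t$. This proves \eqref{law}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BW}]
Let $\mathsf P$ be the momentum operator. Then $0\le H-\mathsf M\le|\mathsf P|$. Because $J$ is bounded and commutes with translations, $\|\mathsf P\Psi\|=O(\eta)$. So \eqref{law} also holds with $\mathsf M$ in place of $H$.

Since $\Gamma\sim\gamma_n\lambda^{j+1}$ and $\ell>j+1$, we may take $t=s/\Gamma$ for any fixed $s\ge0$. Thus the characteristic function of $(\mathsf M-M)/\Gamma$ converges pointwise to $e^{-|s|/2}$, and L\'evy's continuity theorem applies. The limit law has no atoms, so the largest atom tends to zero.
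\end{proof}

\appendix
\section{The Attractive Bose Gas}\label{app}
The spectral decomposition of \eqref{LL} on symmetric functions is known from the Bethe ansatz \cite{McG,HO}. At zero total momentum, $E_n$ is a simple eigenvalue with eigenfunction \eqref{McGuire}, and the rest of the spectrum is $[E_{n-1},\infty)$, where $E_1=0$. Local correlations of this state have been studied by Bethe ansatz methods, for example in \cite{PC}. We give a direct derivation of the formula that we need.

\begin{lem}\label{lem-corr}
For $2\le j\le n$,
$$
I_{n,j}:=\frac{n!}{(n-j)!}\int|\psi_n(0,\dots,0,x_{j+1},\dots,x_n)|^2dx_{j+1}\cdots dx_n=g^{j-1}\big((j-1)!\big)^2\binom{n+j-1}{2j-1}.
$$
\end{lem}

\begin{proof}
Order the points, and let $s_1,\dots,s_{n-1}$ be the gaps between them. Then $|\psi_n|^2=c_n^2\exp(-g\sum_ii(n-i)s_i)$. The normalization is therefore $n!\,c_n^2=\prod_{i=1}^{n-1}g\,i(n-i)$.

Suppose that exactly $a$ of the $n-j$ free points lie to the left of the $j$ coinciding ones. There are $(n-j)!$ such orderings, and in each of them the gaps $s_{a+1},\dots,s_{a+j-1}$ are absent. Hence
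$$
I_{n,j}=\sum_{a=0}^{n-j}\ \prod_{i=a+1}^{a+j-1}g\,i(n-i)=g^{j-1}\big((j-1)!\big)^2\sum_{a=0}^{n-j}\binom{a+j-1}{j-1}\binom{n-a-1}{j-1}.
$$
The last sum counts the subsets of $\{1,\dots,n+j-1\}$ with $2j-1$ elements, according to their middle element $a+j$.
\end{proof}

\end{document}
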